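\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
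\DeclareMathOperator{\Gap}{Gap}

\title{A local limit theorem on simple Lie groups\\ without Diophantine assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Bougerol's local limit theorem on every non-compact simple Lie group for an open set of symmetric probability measures, with no assumption of absolute continuity, of algebraicity or of Diophantine type. The theorem covers all symmetric measures close to an absolutely continuous one. It also covers the simple random walk with steps $\exp(\pm\eps X_i)$ for all small $\eps$, whenever the $X_i$ generate the Lie algebra. On $\PSL_2(\R)$ we determine, up to a nowhere dense set, the tuples whose simple random walk satisfies the theorem. No spectral gap is known in this generality. We prove a weaker gap, of size $t^{-19/10}$ at frequency $e^t$, and show that it suffices.
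\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure on a Lie group $G$ and let $\mu^n$ be its $n$-th convolution power. A \emph{local limit theorem} (LLT) describes the mass that $\mu^n$ gives to bounded sets. It provides a normalisation under which $\mu^n$, recentred if necessary, converges to a non-zero Radon measure. Such theorems are known on abelian groups \cite{Sto}, on compact groups \cite{KI}, for Euclidean motions acting on $\R^d$ \cite{V15} and on nilpotent groups \cite{BB}. They apply to finitely supported measures, and they ask nothing of the support beyond a qualitative non-degeneracy. In this paper we prove an LLT of this kind on non-compact simple Lie groups, where the known results require either some absolute continuity or a Diophantine condition.

Let $G$ be a connected non-compact simple Lie group with finite centre, and let $\rho$ be the norm of the convolution by $\mu$ on $L^2(G)$. Let $\ell$ be the real rank of $G$ plus twice the number of positive indivisible restricted roots. Under an absolute continuity assumption on $\mu$, Bougerol \cite{Bou} found a positive continuous function $\psi$ such that
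\begin{equation}\label{LLT}
\lim_{n\to\infty}\ \frac{n^{\ell/2}}{\rho^{n}}\int_G f\,d\mu^n=\int_G f(g)\psi(g)\,dg\qquad\text{for all } f\in C_c(G).
\end{equation}
We say that $\mu$ \emph{satisfies the LLT} when this holds.

The first results for finitely supported measures are due to Kogler \cite{Kog}. He proved \eqref{LLT} for test functions on the symmetric space, provided that $\mu$ acts as a quasicompact operator on $L^2$ of the Furstenberg boundary. He checked this spectral gap for symmetric measures which are Diophantine and lie very close to the identity in terms of their Diophantine constants. His examples come from matrices with algebraic entries. As far as we know, spectral gaps of this type have not been established for any open set of generators, or for almost every choice of generators, even in $\mathrm{SU}(2)$ (see \cite{PS}).

\begin{example}
In $\mathrm{SL}_2(\R)$, let $\mu_x$ be the uniform measure on the four matrices
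\[
\begin{pmatrix}1&\pm x\\0&1\end{pmatrix},\qquad \begin{pmatrix}1&0\\ \pm x&1\end{pmatrix}.
\]
By Corollary \ref{cor-identity} below, there is $x_0>0$ such that $\mu_x$ satisfies the LLT, with $\ell=3$, for \emph{every} real number $x\in(0,x_0)$. The number $x$ may be a Liouville number. It may also be an algebraic number of very large height, and the group it defines need not be free.
\end{example}

Our main result, Theorem \ref{thm-main}, says that the LLT follows from a single inequality, at one time and one scale. This is an open condition on $\mu$. We then check it near absolutely continuous measures and near a large class of algebraic measures. All the limit theorems hold on the group itself, and not only on its symmetric space.

\subsection{The local limit theorem}

Let $d=\dim G$. Fix a right-invariant Riemannian metric, write $|g|$ for the distance from $g$ to the identity, and put $B_R=\{g:|g|\le R\}$. We call $\mu$ \emph{admissible} if it is symmetric and its support is compact and generates a dense subgroup. We set
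\[
V=V(\mu)=\rho^{-2}\int_G(1+|g|^2)\,d\mu(g)\ \ge 1 .
\]
Let $\pi_0$ be the quasi-regular representation of $G$ on $L^2(\Omega)$, where $\Omega$ is the Furstenberg boundary.

\begin{theorem}[LLT from one scale]\label{thm-main}
There is $c=c(G)>0$ with the following property. Let $\mu$ be admissible. Suppose that there are a real number $t>0$ and an integer $n$ such that
\begin{equation}\label{onescale}
t\le n\le \frac{c\,t^3}{V}\qquad\text{and}\qquad \mu^{2n}(B_{e^{-t}})\le \rho^{2n}e^{-(d-c)t}.
\end{equation}
Then $\mu$ satisfies the LLT. The limit density $\psi(g)$ is a positive multiple of $\langle\pi_0(g)\eta,\eta\rangle$, where $\eta\in L^2(\Omega)$ is the unique positive unit vector with $\pi_0(\mu)\eta=\rho\eta$.
\end{theorem}

The ball $B_{e^{-t}}$ has volume about $e^{-dt}$. So \eqref{onescale} asks that, once, the normalised walk should not give much more than its share to a small ball. Nothing is assumed at finer scales.

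\subsection{Applications of the LLT}

Call a symmetric probability measure $\mu_0$ \emph{stable} if, for every $V_0>0$, it has a weak neighbourhood in which every symmetric compactly supported probability measure $\mu$ with $\int|g|^2d\mu\le V_0$ satisfies the LLT.

\begin{theorem}[Perturbations of densities]\label{thm-density}
Every symmetric absolutely continuous probability measure on $G$ is stable.
\end{theorem}

In particular, \emph{every} dense subgroup of $G$ carries finitely supported measures that satisfy the LLT. The same proof applies to walks with few generators.

\begin{corollary}[Walks with small steps]\label{cor-identity}
Let $X_1,\dots,X_k$ generate the Lie algebra of $G$. There is $\eps_0>0$ such that, for all $0<\eps<\eps_0$ and all $Y_i$ with $\|Y_i-X_i\|<\eps_0$, the measure $\frac1{2k}\sum_i(\delta_{\exp\eps Y_i}+\delta_{\exp(-\eps Y_i)})$ satisfies the LLT.
\end{corollary}

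The next result has no smallness assumption. Put
\[
\rho_{\rm sub}(\mu)=\limsup_{n\to\infty}\ \sup_H\ \mu^n(H\cap B_1)^{1/n},
\]
where $H$ runs over the proper closed connected subgroups of $G$, including the trivial one.

\begin{theorem}[Perturbations of algebraic measures]\label{thm-algebraic}
Assume that $G$ has trivial centre. Let $\mu_0$ be admissible and finitely supported. Suppose that, in some basis of the Lie algebra, $\Ad g$ has algebraic entries for every $g$ in the support. If $\rho_{\rm sub}(\mu_0)<\rho(\mu_0)$, then $\mu_0$ is stable.
\end{theorem}

For $\mathbf g=(g_1,\dots,g_k)\in G^k$, let $\mu_{\mathbf g}=\frac1{2k}\sum_i(\delta_{g_i}+\delta_{g_i^{-1}})$.

\begin{corollary}[The threshold on $\PSL_2(\R)$]\label{cor-psl}
Let $G=\PSL_2(\R)$ and $k\ge2$. Consider the open set
\[
\mathcal W=\{\mathbf g\in G^k:\ \rho(\mu_{\mathbf g})>\sqrt{2k-1}/k\}.
\]
The measure $\mu_{\mathbf g}$ satisfies the LLT for all $\mathbf g$ in an open dense subset of $\mathcal W$, and for no $\mathbf g$ outside $\mathcal W$.
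\end{corollary}

The set $\mathcal W$ contains all tuples with $\sum_i\Xi(g_i)>\sqrt{2k-1}$, where $\Xi(g)=\langle\pi_0(g)1,1\rangle$ is the Harish-Chandra function.

\medskip
\noindent\emph{Remark.} We treat only symmetric measures, and we do not prove that $\pi_0(\mu)$ is quasicompact. We also do not know whether $\rho_{\rm sub}<\rho$ implies the LLT for all admissible measures.

\subsection{Historical remarks}

Spectral gaps for dense subgroups with algebraic entries go back to Bourgain and Gamburd \cite{BG} and to Benoist and de Saxc\'e \cite{BdS} on compact groups. On non-compact groups they are due to Bourgain and Yehudayoff \cite{BY} and to Boutonnet, Ioana and Salehi Golsefidy \cite{BIS}. These works rest on discretised sum-product estimates. We use such an estimate only for Theorem \ref{thm-algebraic} and its corollary.

Without arithmetic assumptions, Varj\'u \cite{V13} proved on compact semisimple groups a gap of size $t^{-A}$ at frequency $e^t$, with $A\le2$. He used it in \cite{V15} to obtain an LLT for Euclidean motions. Our proof owes two ideas to these papers. One is that a slowly closing gap can be enough for an LLT. The other is to refine the scale by small steps, using the multiplicity principle of Sarnak and Xue \cite{SX} at each step.

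Several other tools are borrowed. We decompose functions along coadjoint orbits, in the spirit of Nelson and Venkatesh \cite{NV}. We combine the IMS localisation formula \cite{CFKS} with F\o lner sets of the kind constructed by Tessera \cite{Tes}. The last part of the proof follows the Fourier-analytic scheme of \cite{Bou,Kog}. There, analytic perturbation theory is replaced by Herz's majorisation principle \cite{Her}, Carne's formula \cite{Car} and the variational description of the variance that underlies the work of Kipnis and Varadhan \cite{KV}.

\subsection{The principle behind the proof of Theorem \ref{thm-main}}

Suppose that the normalised walk damps oscillations of frequency $e^t$ at a rate $\gamma(t)$. On a non-compact simple group, one step of the walk can multiply a frequency by a constant. Hence $t$ itself diffuses, and in time $n$ it moves by about $\sqrt n$. The damping is felt before the frequency wanders off only if $\gamma(t)\gg t^{-2}$. The same threshold appears when the walk is confined to a ball of radius $R$, which costs $R^{-2}$. We therefore need a gap $t^{-A}$ with $A$ \emph{strictly} less than $2$.

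Say that a measure is flat at scale $e^{-t}$ if it has a moderate $L^2$ norm after smoothing at that scale. We iterate three implications.
\begin{enumerate}
\item A gap $\gamma$ at frequency $e^t$ makes the confined walk flat at scale $e^{-t}$ in time about $t/\gamma$.
\item If a measure is flat at scale $e^{-t}$, then its convolution power of order about $x^{14/5}$ is flat at scale $e^{-xt}$.
\item Flatness at scale $e^{-xt}$ in time $n$ gives a gap of about $xt/n$ at frequency $e^{xt}$, for the unconfined walk.
\end{enumerate}
Together they turn $\gamma$ into $x^{-9/5}\gamma$, so that the margin over $t^{-2}$ grows at each round. Everything depends on the inequality $14/5<3$. For $\mathfrak{sl}_2$, the multiplicity principle alone gives the exponent $3$. We gain by noting that convolution preserves coadjoint orbits. To control one orbit, it is enough to know flatness at a coarser scale, which was reached earlier.

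\subsection{Organization of the paper}

Section \ref{sec-prelim} fixes notation and proves two preliminary lemmas. Section \ref{sec-amp} establishes the second implication above. Section \ref{sec-gap} establishes the other two and deduces the weak spectral gap. In Section \ref{sec-llt} we derive the LLT, and in Section \ref{sec-appl} its applications.

\section{Notation and preliminary background}\label{sec-prelim}

\subsection{Set-up and notation}

Let $\kg$ be the Lie algebra of $G$ and let $G=KAN$ be an Iwasawa decomposition. We scale the metric so that $\|\Ad g\|\le e^{|g|}$, and we fix $C_0$ with $\vol(B_R)\ll e^{C_0R}$. Unless otherwise stated, in Sections \ref{sec-prelim}--\ref{sec-gap} the constants $C$, the implied constants and the meaning of ``large'' depend only on $G$.

We denote by $\lambda$ and $\sR$ the left and right regular representations. For a finite measure $\nu$, we write $\check\nu$ for its image under inversion and $\|\nu\|$ for the operator norm of $\lambda(\nu)$. This norm is monotone on positive measures. Pairing $\nu*1_{B_1}$ with $1_{B_{R+1}}$ shows that $\nu(B_R)\ll e^{C_0R}\|\nu\|$ for $\nu\ge0$.

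For large $t$, let $\phi_t$ be the probability density on $G$ obtained by rescaling a fixed smooth even bump function on $\kg$. We arrange that $\phi_t$ is supported in $B_{e^{-t}}$ and that $\phi_t\gg e^{dt}$ on $B_{e^{-t}/2}$. In a unitary representation $\pi$, put $\|v\|_{H^1}^2=\|v\|^2+\sum_i\|d\pi(X_i)v\|^2$, where $(X_i)$ is an orthonormal basis of $\kg$. Then
\begin{equation}\label{H1}
\|v-\pi(\phi_t)v\|\ll e^{-t}\|v\|_{H^1},\qquad \|\pi(\phi_t)v\|_{H^1}\ll e^{t}\|v\| .
\end{equation}
For functions supported in $B_R$, the $H^1$ norms attached to $\lambda$ and to $\sR$ agree up to a factor $O(e^R)$. Hence, for such a function $F$,
\begin{equation}\label{leftright}
\|(\delta_e-\phi_t)*F*\phi_s\|_2+\|\phi_s*F*(\delta_e-\phi_t)\|_2\ll e^{R+s-t}\|F\|_2 .
\end{equation}

Given a symmetric probability measure $\mu$, we set
\[
\sigma=\mu/\rho,\qquad \tau=\sigma*\sigma,\qquad \cE(v)=\langle v-\pi(\tau)v,v\rangle .
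\]
Thus $\|\tau\|=1$ and $0\le\lambda(\tau)\le1$. On $L^2(G)$ the form $\cE$ always refers to $\pi=\lambda$. Its square root is a seminorm that is invariant under right translations.

The \emph{confined measure} $\tau_{n,R}$ is defined as follows. Restrict $\tau^{\otimes n}$ to the sequences $(s_1,\dots,s_n)$ such that $|s_j\cdots s_i|\le R$ for all $i\le j$, and take the image under $(s_i)\mapsto s_n\cdots s_1$. This measure is symmetric and supported in $B_R$. It satisfies
\[
\tau_{n,R}\le\tau^n,\qquad \tau_{n+n',R}\le\tau_{n,R}*\tau_{n',R}.
\]

\subsection{Flatness}

For a finite positive measure $\nu$, we measure flatness at scale $e^{-t}$ by
\[
Z(\nu,t)=\|\nu*\phi_t\|_2^2 .
\]

\begin{lemma}\label{lem-Z}
For large $s$ and $t$ the following hold.
\begin{enumerate}
\item[(a)] $Z(\nu,t)\asymp Z(\nu,t-1)\asymp e^{dt}\,(\check\nu*\nu)(B_{e^{-t}})$.
\item[(b)] $Z(\nu,t)\ll\|\nu*p\|_2^2$ for every probability density $p$ supported in $B_{e^{-t}}$. In particular $Z(\nu,s)\ll Z(\nu,t)$ if $s\le t$.
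\item[(c)] $Z(\nu,t)$ is monotone in $\nu$, and $Z(\omega*\nu,t)\le\|\omega\|^2Z(\nu,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\phi_t\ll\phi_{t-1}$, and $\phi_{t-1}$ is bounded by a sum of $O(1)$ right translates of $\phi_t$. This gives the first part of (a). The second part follows from $Z(\nu,t)=\int\phi_t*\phi_t\,d(\check\nu*\nu)$. For (b), use $\phi_t\ll p*\phi_{t-2}$. Part (c) is clear.
\end{proof}

\subsection{Mixing and localisation}

The first lemma is a mixing inequality, close to those of \cite{BY,BIS}.

\begin{lemma}\label{lem-mixing}
For $F,F'\in L^2(G)$ and $v\in G$,
\[
\int_{B_1}\big|\langle\sR(u)(\sR(v)-1)F,F'\rangle\big|^2du\ll |v|\,\|F\|_2^2\|F'\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $X$ be conjugate to a restricted root vector. There is $Y$ with $[Y,X]=X$ such that the elements $n_xa_s=\exp(xX)\exp(sY)$ form a closed $ax+b$ subgroup. The restriction of $\sR$ to this subgroup is a multiple of its regular representation. It can therefore be realised on a space $L^2(\R;\mathcal H)$ by the formulas $n_xF(y)=e^{ixy}F(y)$ and $a_sF(y)=e^{s/2}F(e^sy)$. Plancherel's theorem in the variable $x$ gives
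\[
\iint|\langle n_xa_sF,F'\rangle|^2e^{-s}\,dx\,ds\le2\pi\|F'\|^2\int\|F(y)\|^2\frac{dy}{|y|}.
\]
Replace $F$ by $(n_z-1)F$. As $|e^{izy}-1|^2\le2|zy|$, the right-hand side is then at most $4\pi|z|\|F\|^2\|F'\|^2$. Now replace $F'$ by its translates under a compact subset of $G$, and average. This proves the lemma for $v=\exp(zX)$, with any fixed compact set in place of $B_1$.

Such vectors $X$ span $\kg$, by simplicity. A small element $v$ is thus a product of $d$ elements $\exp(z_iX_i)$ with $|z_i|\ll|v|$, and we conclude by telescoping. If $v$ is not small the estimate is trivial.
\end{proof}

The second lemma says that confinement to a ball of radius $R$ costs $O(VR^{-2})$.

\begin{lemma}\label{lem-IMS}
For large $R$ there is a family $(\Phi_y)$ of non-negative functions on $G$, indexed by a measure space and each supported in a right translate of $B_R$, such that for all $g,x\in G$,
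\begin{equation}\label{partition}
\int\Phi_y(x)^2dy=1,\qquad \int|\Phi_y(gx)-\Phi_y(x)|^2dy\ll\frac{|g|^2}{R^2}.
\end{equation}
Consequently, for all $F\in L^2(G)$,
\begin{equation}\label{IMS}
\int\cE(\Phi_yF)\,dy\le\cE(F)+CVR^{-2}\|F\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $f\ge0$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $|\cdot|_N$ be the distance to the identity for an invariant Riemannian metric on $N$. On $AN$, with its left Haar measure $da\,dn$, let $\varphi$ be the unit vector of $L^2$ proportional to
\[
f(\|\log a\|/R)\,f(e^{-C'R}|n|_N).
\]
We have $a_0n_0\cdot an=a_0a\cdot(a^{-1}n_0a)n$, and the volume of balls in $N$ is doubling. So, if $C'$ is large enough, the derivative of $\varphi$ along left translation by any unit vector has $L^2$ norm $O(1/R)$. Since $N$ is exponentially distorted in $G$, the support of $\varphi$ lies in $B_{O(R)}$.

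For $x=kb$ with $k\in K$ and $b\in AN$, and for $y\in AN$, put $\Phi_y(x)=\varphi(by)$. The first part of \eqref{partition} is clear. The second part follows by integrating the derivative bound along a geodesic from $e$ to $g$. The function $\Phi_y$ is supported in $B_{O(R)}y^{-1}$, and we rescale $R$.

Finally, $\int\Phi_y(x)\Phi_y(x')dy=1-\frac12\int|\Phi_y(x)-\Phi_y(x')|^2dy$. Insert this in $\int\langle\tau*(\Phi_yF),\Phi_yF\rangle dy$ and use $\int|g|^2d\tau\le4V$ to obtain \eqref{IMS}.
\end{proof}

\section{Amplification of flatness}\label{sec-amp}

In this section we prove that flatness at one scale implies flatness at finer scales, after a controlled number of convolutions.

\begin{proposition}[Amplification]\label{prop-amp}
There is $C>0$ with the following property. For every $L\ge1$ there is $\eps>0$ such that the following holds for $t$ large in terms of $L$. Let $\nu$ be a symmetric positive measure supported in $B_{\eps t}$, with $\|\nu\|\le1$ and $Z(\nu,t)\le e^{t/50}$. Then
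\[
Z(\nu^j,xt)\le e^{t}\qquad\text{for all } x\in[1,L]\text{ and all integers } j\ge Cx^{14/5}.
\]
\end{proposition}

We pass from $t$ to $(1+\kappa)t$, where $\kappa$ is small, and we sort the new frequencies according to the dimension $2m$ of their coadjoint orbit. The frequencies of type $m$ raise $Z$ by a factor at most $e^{3m\kappa t}$. On the other hand, convolving with a measure that is flat at scale $e^{-4t/5}$ damps them by a factor close to $e^{-3mt/5}$.

Throughout this section, $\kappa$ is small in terms of $G$, then $\eps$ is small in terms of $\kappa$, and $t$ is large in terms of both. We write $X\lessapprox Y$ for $X\le e^{C\eps t}Y$. We set
\[
t'=(1+\kappa)t,\qquad h=e^{(1/2+\kappa)t},\qquad h_1=e^{(1/2+2\kappa)t}.
\]
The group $G$ acts on $\kg^*$ by $g\xi=\xi\circ\Ad g^{-1}$. Balls in $\kg^*$ are denoted by $B(\xi,r)$.

\subsection{Decomposition in frequency}

Fix an even function $\varphi\ge0$ in $C_c^\infty(\kg)$, supported in the unit ball, with $\int\varphi^2=1$. For $\xi\in\kg^*$, let $\chi_\xi$ be the image under $\exp$ of the measure $h^{d/2}\varphi(hX)e^{i\xi(X)}dX$. We identify $\chi_\xi$ with its density, so that $\|\chi_\xi\|_2\asymp1$. The operator $\lambda(\chi_\xi)$ is self-adjoint. Plancherel's theorem on $\kg$ gives, for $F\in L^2(G)$,
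\begin{equation}\label{frame}
\int_{\kg^*}\|\chi_\xi*F\|_2^2\,d\xi=\|F\|_2^2,\qquad\text{hence}\qquad F=\int_{\kg^*}\chi_\xi*\chi_\xi*F\,d\xi\quad\text{weakly}.
\end{equation}
For $\Sigma\subset\kg^*$, put
\[
\cZ(\nu,\Sigma)=\int_\Sigma\|\nu*\chi_\xi\|_2^2\,d\xi .
\]

\begin{lemma}\label{lem-sieve}
Let $\nu$ be a finite positive measure and let $e^s\ge h$. Then $\cZ(\nu,B(\xi_0,e^s))\ll Z(\nu,s)$ for every $\xi_0$, and $Z(\nu,s)\ll\cZ(\nu,B(0,e^s))$.
\end{lemma}

\begin{proof}
For a Schwartz function $w$ on $\kg^*$, put $\hat w(X)=\int w(\xi)e^{i\xi(X)}d\xi$. We have
\[
\int w(\xi)\|\nu*\chi_\xi\|_2^2\,d\xi=\int k\,d(\check\nu*\nu),\qquad k(u)=\int\chi_0(y)\chi_0(u^{-1}y)\,\hat w\big(\log y-\log(u^{-1}y)\big)dy .
\]
In the last integral, the argument of $\hat w$ has norm $\asymp|u|$.

For the first bound, choose $w\ge1_{B(\xi_0,e^s)}$ such that $\hat w$ is supported in $\{\|X\|\le e^{-s}\}$ and $|\hat w|\ll e^{ds}$. Then $|k|\ll e^{ds}$, and $k$ vanishes outside $B_{O(e^{-s})}$.

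For the second bound, choose $0\le w\le1_{B(0,e^s)}$ such that $\hat w\ge0$, and $\hat w\gg e^{ds}$ on $\{\|X\|\le e^{-s}\}$. Then $k\ge0$, and $k\gg e^{ds}$ on a ball of radius $\asymp e^{-s}$. In both cases Lemma \ref{lem-Z}(a) concludes.
\end{proof}

Convolution moves frequencies along coadjoint orbits. To make this precise, set
\[
S(\zeta,\xi)=\{g\in B_{\eps t+1}:\ \|\zeta-g\xi\|\le2h_1\}.
\]

\begin{lemma}\label{lem-diag}
Let $\nu$ be a positive measure on $B_{\eps t}$ with $\|\nu\|\le1$, and let $\|\xi\|\le e^{t'}$. Then
\[
\|\chi_\zeta*\nu*\chi_\xi\|_1\le\vol(S(\zeta,\xi))^{1/2}\,\|\chi_\zeta*\nu*\chi_\xi\|_2+r(\zeta,\xi),
\]
where $\int r(\zeta,\xi)\,d\zeta\le e^{-10dt}$.
\end{lemma}

\begin{proof}
Let $g\in B_{\eps t}$. If $\|\zeta-g\xi\|\le h_1$, then $\chi_\zeta*\delta_g*\chi_\xi$ is supported in $S(\zeta,\xi)$, because $e^{\eps t}\|\xi\|/h=o(h_1)$.

Suppose now that $\|\zeta-g\xi\|>h_1$. Write $\exp(X)g\exp(Y)=g\exp(W)$ with $\|X\|,\|Y\|\le1/h$, and take $X,W$ as variables. Then $Y=W-\Ad(g^{-1})X+Y'$, where $Y'$ is analytic in $(\Ad(g^{-1})X,W)$ and vanishes when $X=0$ or $W=0$. The density of $\chi_\zeta*\delta_g*\chi_\xi$ in the variable $W$ is
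\[
e^{i\xi(W)}\int h^d\varphi(hX)\varphi(hY)\,J(X,W)\,e^{i\xi(Y')}\,e^{i(\zeta-g\xi)(X)}dX,
\]
where $J$ is a Jacobian. Use the rescaled variable $hX$. All derivatives of $\xi(Y')$ are $O(e^{t'+2\eps t}h^{-2})=O(1)$, and the $k$-th derivatives of $\varphi(hY)J$ are $O_k(e^{k\eps t})$. Integration by parts gives, for every $k$,
\[
\|\chi_\zeta*\delta_g*\chi_\xi\|_1\ll_k\big(e^{\eps t}h/\|\zeta-g\xi\|\big)^k .
\]
Let $r(\zeta,\xi)$ be the integral of the left-hand side against $\nu$, over the set of $g$ with $\|\zeta-g\xi\|>h_1$. Since $h_1/h=e^{\kappa t}$ and $\nu(G)\lessapprox1$, the bound on $\int r\,d\zeta$ follows by taking $k$ large. The $L^1$ norm of $\chi_\zeta*\nu*\chi_\xi$ outside $S(\zeta,\xi)$ is at most $r(\zeta,\xi)$. On $S(\zeta,\xi)$ we apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Coadjoint orbits}

Let $\cV_m\subset\kg^*$ be the set of points whose orbit has dimension at most $2m$. It is a $G$-invariant algebraic cone, and $\cV_0=\{0\}$. We claim that
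\begin{equation}\label{dimV}
\dim\cV_m\le3m .
\end{equation}
Let $\mathrm{rk}$ be the rank of $\kg_\C$. The fibres of the adjoint quotient $\kg_\C\to\C^{\mathrm{rk}}$ are finite unions of orbits \cite{Kos}, so $\dim\cV_m\le2m+\mathrm{rk}$. In a complex simple Lie algebra, every non-zero orbit has dimension at least that of the minimal nilpotent orbit. This dimension is $2h^\vee-2$, where $h^\vee$ is the dual Coxeter number \cite{Wan}, so it is at least twice the rank. A non-zero element of $\kg$ has a non-zero component in each simple factor of $\kg_\C$. Hence $m\ge\mathrm{rk}$ as soon as $\cV_m\ne\{0\}$, and \eqref{dimV} follows.

The ball $B(0,e^{t'})$ is covered by $B(0,e^t)$ and the sets
\[
\Sigma_m=\{\xi\in B(0,e^{t'}):\ \dist(\xi,\cV_m)<e^t\le\dist(\xi,\cV_{m-1})\},\qquad1\le m\le d/2 .
\]
Write $\zeta\sim\xi$ when $S(\zeta,\xi)\neq\emptyset$. Let $\Sigma_m^+\supset\Sigma_m$ be the set of $\zeta$ such that $\zeta\sim\xi$ for some $\xi\in\Sigma_m$.

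\begin{lemma}\label{lem-orbits}
There is $C_1=C_1(G)$ such that the following hold.
\begin{enumerate}
\item[(a)] The set $\Sigma_m^+$ can be covered by $\lessapprox e^{3m\kappa t}$ balls of radius $e^t$.
\item[(b)] Let $\mathcal O_\zeta=\{\xi\in\Sigma_m:\zeta\sim\xi\}$, and let $N_\zeta$ be the least number of balls of radius $e^{4t/5}$ that cover $\mathcal O_\zeta$. Then for all $\xi\in\mathcal O_\zeta$ and all $\zeta'$,
\[
N_\zeta\,\vol(S(\zeta',\xi))\lessapprox e^{-(3m/5-C_1\kappa)t}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The points of $\Sigma_m^+$ have norm $\lessapprox e^{t'}$ and lie at distance $\lessapprox e^t$ from $\cV_m$. The claim follows from \eqref{dimV} and the standard bound for covering numbers of algebraic sets \cite{Won}.

(b) The $2m$-th singular value of the linear map $X\mapsto X\cdot\xi$ is a continuous semialgebraic function of $\xi$, homogeneous of degree one, with zero set $\cV_{m-1}$. By the \L ojasiewicz inequality it is $\gg e^{t'-q\kappa t}$ on $\Sigma_m$, for some $q=q(G)$. So there is a subspace $U\subset\kg$ of dimension $2m$ on which $\|X\cdot\xi\|\gg e^{t'-q\kappa t}\|X\|$.

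On the ball of radius $e^{4t/5-t'}$ in $U$, the differential of $X\mapsto\exp(X)\xi$ differs from $X\mapsto X\cdot\xi$ by $O(e^{4t/5})$. This map therefore expands distances on that ball by a factor $\gg e^{t'-q\kappa t}$. We obtain a family of elements $u_k\in B_1$, of cardinality
\[
\gg e^{2m(3/10-(q+3)\kappa)t},
\]
such that the points $u_k\xi$ are $e^{(1/2+3\kappa)t}$-separated and lie within $O(e^{4t/5})$ of $\xi$.

Every point of $\mathcal O_\zeta$ lies within $O(e^{\eps t}h_1)$ of $B_{2\eps t+2}\,\xi$. So there are $\gtrapprox N_\zeta$ elements $g_i\in B_{2\eps t+2}$ such that the points $g_i\xi$ are $e^{4t/5+10\eps t}$-separated. Finally, $S(\zeta',\xi)$ is contained in a left translate of
\[
S_0=\{g\in B_{2\eps t+2}:\ \|g\xi-\xi\|\le e^{2\eps t}h_1\}.
\]
The sets $g_iu_kS_0$ are pairwise disjoint. Indeed, for $g\in g_iu_kS_0$ the point $g\xi$ determines first $i$ and then $k$. All these sets lie in $B_{4\eps t+5}$, which has volume $\lessapprox1$. This proves (b) with $C_1=d(q+3)$.
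\end{proof}

\subsection{End of proof}

\begin{lemma}[One step]\label{lem-step}
Let $\nu_0,\nu_1$ be positive measures on $B_{\eps t}$ with $\|\nu_i\|\le1$. Suppose that $Z(\nu_1,t)\le Z_1$ and $Z(\nu_0,4t/5)\le Z_0$, where $Z_0,Z_1\ge1$. Then
\[
\cZ(\nu_1,\Sigma_m)\lessapprox e^{3m\kappa t}Z_1,\qquad
\cZ(\nu_1*\nu_0,\Sigma_m)\lessapprox e^{3m\kappa t}Z_1\cdot e^{-(3m/5-C_1\kappa)t}Z_0 .
\]
\end{lemma}

\begin{proof}
Lemmas \ref{lem-sieve} and \ref{lem-orbits}(a) give $\cZ(\nu_1,\Sigma_m^+)\lessapprox e^{3m\kappa t}Z_1$. This contains the first bound.

Let $\xi\in\Sigma_m$ and put $v(\xi)=\sup_{\zeta}\vol(S(\zeta,\xi))$. By \eqref{frame},
\[
\nu_1*\nu_0*\chi_\xi=\int(\nu_1*\chi_\zeta)*(\chi_\zeta*\nu_0*\chi_\xi)\,d\zeta .
\]
Apply Young's inequality, Lemma \ref{lem-diag}, the Cauchy--Schwarz inequality and \eqref{frame}, in this order. We get
\[
\|\nu_1*\nu_0*\chi_\xi\|_2^2\ll v(\xi)\,\|\nu_0*\chi_\xi\|_2^2\int_{\zeta\sim\xi}\|\nu_1*\chi_\zeta\|_2^2\,d\zeta+e^{-20dt}.
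\]
Integrate over $\xi\in\Sigma_m$ and exchange the two integrals:
\[
\cZ(\nu_1*\nu_0,\Sigma_m)\ll\cZ(\nu_1,\Sigma_m^+)\ \sup_\zeta\int_{\mathcal O_\zeta}v(\xi)\|\nu_0*\chi_\xi\|_2^2\,d\xi+e^{-dt}.
\]
By Lemma \ref{lem-sieve}, $\cZ(\nu_0,\mathcal O_\zeta)\ll N_\zeta Z_0$. Lemma \ref{lem-orbits}(b) now gives the second bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-amp}]
For $i\in\mathbb Z$ put $x_i=(1+\kappa)^i$ and $j_i=\lceil\kappa^{-2}x_i^{14/5}\rceil$. We show by induction that
\begin{equation}\label{induct}
Z(\nu^{j_i},x_it)\lessapprox e^{t/50}\qquad\text{whenever }1/2\le x_i\le2L .
\end{equation}
In this proof, $\eps$ and the constant in $\lessapprox$ may depend on $L$. For $i\le0$, \eqref{induct} follows from Lemma \ref{lem-Z}.

Assume \eqref{induct} up to some index $i\ge0$, and let $i_0$ be the least index with $x_{i_0}\ge\frac45x_i$. Apply Lemma \ref{lem-step} with $x_it$ in place of $t$, with $\nu_1=\nu^{j_i}$ and $\nu_0=\nu^{j_{i_0}}$. The number $\eps$ is replaced there by $O_L(\eps)$. We may take $Z_0,Z_1\lessapprox e^{t/50}$. Put
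\[
\theta=\frac{j_{i+1}-j_i}{j_{i_0}}=\kappa\Big(\frac{14}5\Big(\frac54\Big)^{14/5}+O(\kappa)\Big)\in(0,1).
\]
Since $\lambda(\nu)$ is self-adjoint, the spectral theorem and H\"older's inequality show that $j\mapsto\cZ(\nu^j,\Sigma_m)$ is log-convex. Interpolating between $j_i$ and $j_i+j_{i_0}$ gives
\[
\cZ(\nu^{j_{i+1}},\Sigma_m)\lessapprox e^{t/50}\exp\Big(t\Big[3m\kappa x_i-\theta\Big(\Big(\frac{3m}5-C_1\kappa\Big)x_i-\frac1{50}\Big)\Big]\Big).
\]
We have $mx_i\ge1$ and
\[
\frac{14}5\Big(\frac54\Big)^{14/5}\Big(\frac35-\frac1{50}\Big)=3.03\ldots>3 .
\]
So the expression in square brackets is negative, once $\kappa$ has been fixed small enough in terms of $G$. Moreover $\cZ(\nu^{j_{i+1}},B(0,e^{x_it}))\ll Z(\nu^{j_i},x_it)$ by Lemmas \ref{lem-sieve} and \ref{lem-Z}(c). Adding these bounds and using the second part of Lemma \ref{lem-sieve}, we obtain \eqref{induct} for $i+1$.

The number of steps depends only on $L$. So, for $\eps$ small, the right-hand side of \eqref{induct} is at most $e^{t/2}$. Given $x\in[1,L]$, take the least $i$ with $x_i\ge x$ and apply Lemma \ref{lem-Z}(b) and (c).
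\end{proof}

\section{A weak spectral gap}\label{sec-gap}

Fix $\alpha>0$ with $(C_0+d)\alpha=1/400$. We say that $\Gap(t,\gamma,\epsilon)$ holds if
\[
\|(\phi_t-\phi_{\alpha t})*F\|_2^2\le\gamma^{-1}\cE(F)+\epsilon\|F\|_2^2\qquad\text{for all }F\in L^2(G).
\]
The aim of this section is the following theorem.

\begin{theorem}[Weak spectral gap]\label{thm-gap}
There is $c_0=c_0(G)>0$ with the following property. Let $\mu$ be a symmetric compactly supported probability measure. Suppose that there are $n$, $R>0$ and $t>0$ such that
\begin{equation}\tag{F}\label{F}
R\le c_0t,\qquad t\le n\le c_0tR^2/V,\qquad Z(\tau_{n,R},t)\le e^{c_0t}.
\end{equation}
Then there is $C_\mu$ such that, for all $s\ge C_\mu$ and all $F\in L^2(G)$,
\begin{equation}\label{weakgap}
\|(\phi_s-\phi_{\alpha s})*F\|_2^2\le C_\mu\big(s^{19/10}\cE(F)+s^{-1/10}\|F\|_2^2\big).
\end{equation}
\end{theorem}

\subsection{From a gap to flatness}

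\begin{lemma}\label{lem-A}
Let $t$ be large. Suppose that $\Gap(t,\gamma,1/16)$ holds, with $t^{-2}\le\gamma\le1$. Let $R\le\alpha t$ and $n=\lceil100dt/\gamma\rceil$. Then $Z(\tau_{n,R},t/4)\le e^{t/200}$.
\end{lemma}

\begin{proof}
Let $\cD=B_{R+2}$, let $\mathsf S=\sR(\phi_{t/2})$, and put $T=1_\cD\,\lambda(\tau)\mathsf S^2\,1_\cD$. The operator $\mathsf S$ is self-adjoint and commutes with $\lambda(\tau)$. So $0\le T\le1$, and
\[
\|T\|_{\HS}^2\le\vol(\cD)\|\phi_{t/2}\|_2^2\le e^{dt}.
\]
Let $W$ be the span of the eigenvectors of $T$ with eigenvalue at least $1-\gamma/100$. Let $F\in W$ be a unit vector and put $F'=\mathsf SF$. Then $\|F'\|_2^2\ge0.99$ and $\cE(F')\le\gamma/100$. By hypothesis, $\|(\phi_t-\phi_{\alpha t})*F'\|_2\le0.3$. By \eqref{leftright}, $\|F'-\phi_t*F'\|_2=o(1)$. Hence $\|\phi_{\alpha t}*F'\|_2\ge1/2$. It follows that
\[
\dim W\le4\|\mathsf S\,\lambda(\phi_{\alpha t})1_\cD\|_{\HS}^2\le4\vol(\cD)\|\phi_{\alpha t}\|_2^2\ll e^{t/400}.
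\]
Therefore $\|T^n\|_{\HS}^2\le\dim W+(1-\gamma/100)^{2n-2}\|T\|_{\HS}^2\ll e^{t/400}$.

As $n\ll t^3$, the density $p=\phi_{t/2}^{*2n}$ is supported in $B_{e^{-t/3}}$. Let $x\in B_1$. A confined path started near $x$ never leaves $\cD$. So the kernel of $T^n$, with source point $x$, is at least $\tau_{n,R}*\delta_x*p$. By Lemma \ref{lem-Z}(b),
\[
\|T^n\|_{\HS}^2\ge\int_{B_1}\|\tau_{n,R}*(\delta_x*p*\delta_{x^{-1}})\|_2^2\,dx\gg Z(\tau_{n,R},t/4).\qedhere
\]
\end{proof}

\subsection{From flatness to a gap}

\begin{lemma}\label{lem-C}
There are $\beta>0$ and $C\ge1$ with the following property. Let $R$ be large, and suppose that $R\le\beta t$, $n\ge t$ and $Z(\tau_{n,R},t)\le e^{\beta t}$. Then
\[
\Gap\Big(\frac t4,\ \frac{t}{Cn},\ \frac{CnV}{tR^2}\Big)\quad\text{holds}.
\]
\end{lemma}

\begin{proof}
The constant $\beta$ will be small in terms of $\alpha$. Put $\gamma=\beta t/n\le1/2$, $\cD=B_{R/2}$ and $T=1_\cD\lambda(\tau)1_\cD$. Let $E$ be the spectral projection of $T$ on $[1-\gamma,1]$.

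\emph{Step 1.} On non-negative functions, $T^n$ is dominated by $\lambda(\tau_{n,R})$. So the operator $U=E\lambda(\phi_t)1_\cD$ satisfies
\[
\|U\|_{\HS}^2\le(1-\gamma)^{-2n}\vol(\cD)\,Z(\tau_{n,R},t)\le e^{C'\beta t},
\]
with $C'$ independent of $\beta$. For $F$ supported in $\cD$ we have $\|(1-E)F\|_2^2\le\gamma^{-1}\cE(F)$. Hence
\begin{equation}\label{step1}
\|F\|_2\le\|UF\|_2+\|F-\phi_t*F\|_2+\gamma^{-1/2}\cE(F)^{1/2}.
\end{equation}

\emph{Step 2.} Let $F$ be supported in $B_{R/2-2}$. Put $s=\alpha t/8$ and $F_1=F*(\phi_{t/2}-\phi_s)$. We apply \eqref{step1} to $\sR(u)F_1$ and average over $u\in B_1$. Expanding $U$ in an orthonormal basis and using Lemma \ref{lem-mixing}, we get
\[
\int_{B_1}\|U\sR(u)F_1\|_2^2\,du\ll e^{-s}\|U\|_{\HS}^2\|F\|_2^2 .
\]
The second term of \eqref{step1} is $O(e^{R-t/2}\|F\|_2)$ by \eqref{leftright}. The third is at most $2\gamma^{-1/2}\cE(F)^{1/2}$. If $\beta$ is small enough, we conclude that
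\[
\|F_1\|_2\le2\gamma^{-1/2}\cE(F)^{1/2}+e^{-\alpha t/20}\|F\|_2 .
\]

\emph{Step 3.} Let $\Delta=\phi_{t/4}-\phi_{\alpha t/4}$, and write $F=F*\phi_s+F_1+F*(\delta_e-\phi_{t/2})$. By \eqref{leftright}, the images under $\lambda(\Delta)$ of the first and third terms have norms $O(e^{R-\alpha t/8}\|F\|_2)$ and $O(e^{R-t/4}\|F\|_2)$. Thus
\begin{equation}\label{step3}
\|\Delta*F\|_2^2\ll\gamma^{-1}\cE(F)+e^{-\alpha t/10}\|F\|_2^2 .
\end{equation}
By right invariance, this holds for every $F$ supported in a right translate of $B_{R/2-2}$.

\emph{Step 4.} Let $F\in L^2(G)$ be arbitrary, and take $(\Phi_y)$ from Lemma \ref{lem-IMS} with radius $R/2-2$. By \eqref{partition},
\[
\int\|\Phi_y\cdot(\Delta*F)-\Delta*(\Phi_yF)\|_2^2\,dy\ll e^{-\alpha t/2}\|F\|_2^2 .
\]
Apply \eqref{step3} to each $\Phi_yF$, integrate over $y$ and use \eqref{IMS}. We obtain
\[
\|\Delta*F\|_2^2\ll\gamma^{-1}\cE(F)+\big(\gamma^{-1}VR^{-2}+e^{-\alpha t/10}\big)\|F\|_2^2 .
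\]
The term $e^{-\alpha t/10}$ is smaller than $\gamma^{-1}VR^{-2}$, so the lemma follows.
\end{proof}

\subsection{End of proof}

\begin{proof}[Proof of Theorem \ref{thm-gap}]
Let $L\ge1/\beta$ be a large constant, to be fixed in terms of $G$. Let $\eps\le\alpha$ be given by Proposition \ref{prop-amp} with $16L^2$ in place of $L$.

Suppose that $\Gap(t,\gamma,1/16)$ holds, where $t$ is large in terms of $L$ and $Vt^{-2}\le\gamma\le1$. Let $x\in[L,L^2]$, $R=\eps t/4$ and $n=\lceil100dt/\gamma\rceil$. By Lemma \ref{lem-A}, the measure $\nu=\tau_{n,R}$ satisfies the hypotheses of Proposition \ref{prop-amp} with $t/4$ in place of $t$. So there is an integer $j\ge x$, with $j\ll x^{14/5}$, such that
\[
Z(\tau_{jn,R},4xt)\le Z(\nu^j,4xt)\le e^{t/4}\le e^{4\beta xt}.
\]
By Lemma \ref{lem-C}, $\Gap(xt,\gamma',\epsilon')$ holds with
\[
\gamma'\gg\frac{xt}{jn}\gg x^{-9/5}\gamma,\qquad \epsilon'\le\frac{C_LV}{\gamma t^2}.
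\]
The implied constants in the bound for $\gamma'$ do not depend on $L$. We fix $L$ so large that $\gamma'\ge x^{-19/10}\gamma$. We have shown that, for all $x\in[L,L^2]$,
\begin{equation}\label{recursion}
\Gap(t,\gamma,1/16)\ \Longrightarrow\ \Gap\big(xt,\ x^{-19/10}\gamma,\ C_LV/(\gamma t^2)\big).
\end{equation}
The quantity $\gamma t^2$ is multiplied by $x^{1/10}$ in this implication. So if $\gamma t^2\ge16C_LV$, we can iterate \eqref{recursion} indefinitely. Every real number at least $L$ is a product of elements of $[L,L^2]$. Hence \eqref{weakgap} holds for all $s\ge Lt$.

It remains to start the iteration. Condition \eqref{F} implies $R^2\ge1/c_0$, so $R$ and $t$ are as large as we wish when $c_0$ is small. Lemma \ref{lem-C} then gives $\Gap(t/4,\gamma,Cc_0)$ with $\gamma=t/(Cn)\le1$. Moreover $\gamma t^2\ge V/(Cc_0^3)$. This is enough if $c_0$ is small.
\end{proof}

\section{Local limit theorem}\label{sec-llt}

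In this section we prove the following statement. Constants may now depend on $\mu$.

\begin{theorem}\label{thm-llt}
Let $\mu$ be admissible, and suppose that some convolution power of $\mu$ satisfies \eqref{F}. Then the conclusion of Theorem \ref{thm-main} holds.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $R=c_0t$. By Lemma \ref{lem-Z} and \eqref{onescale},
\[
Z(\tau_{n,R},t)\le Z(\sigma^n,t)\ll e^{dt}\sigma^{2n}(B_{e^{-t}})\le e^{ct}.
\]
Also $t\ge c^{-1/2}$. So \eqref{F} holds if $c$ is small, and Theorem \ref{thm-llt} applies.
\end{proof}

We turn to the proof of Theorem \ref{thm-llt}. Since $1-\lambda(\tau)^m\le m(1-\lambda(\tau))$, inequality \eqref{weakgap} holds for $\mu$ itself. The support of $\tau$ generates a subgroup of index at most $2$ in a dense subgroup. As $G$ is connected, this subgroup is dense.

Let $M$ be the centraliser of $A$ in $K$, so that $\Omega=G/MAN=K/M$. A representation induced from a unitary representation of $MAN$ acts on a space $L^2(\Omega;\mathcal H)$ by
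\[
\pi(g)v(x)=J(g,x)^{1/2}\,(g\cdot v)(x),\qquad (g\cdot v)(x)=U(g,x)v(g^{-1}x).
\]
Here $J$ is the Radon--Nikodym cocycle and $U$ is a unitary cocycle. We call such representations \emph{induced}. The regular representation is induced. So are the spherical principal series $\pi_r$, for $r\in\ka^*$, which act on $L^2(\Omega)$ by
\[
\pi_r(g)v(x)=e^{-ir(\sa(g,x))}\pi_0(g)v(x),
\]
where $\sa(g,kM)$ is the logarithm of the $A$-component of $g^{-1}k$.

Since $MAN$ is amenable, $\|\pi(\omega)\|\le\|\omega\|$ for every induced $\pi$ and every finite complex measure $\omega$. So $0\le\pi(\tau)\le1$, and \eqref{weakgap} holds in every induced representation. If $|v|\in L^2(\Omega)$ denotes the pointwise norm of $v$, then $|\pi(g)v|=\pi_0(g)|v|$. In particular $\cE(|v|)\le\cE(v)$. This is Herz's majorisation principle.

\subsection{The ground state}

A sequence of unit vectors $v_k$, in induced representations $\pi^k$, is called \emph{tame} if there are $t_k\to\infty$ such that
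\[
t_k^{19/10}\cE(v_k)\to0\qquad\text{and}\qquad\|v_k-\pi^k(\phi_{t_k})v_k\|\to0 .
\]

\begin{lemma}\label{lem-tame}
\begin{enumerate}
\item[(a)] Tame sequences exist.
\item[(b)] Every tame sequence satisfies $\lim_{\delta\to0}\limsup_k\sup_{|u|\le\delta}\|\pi^k(u)v_k-v_k\|=0$.
\item[(c)] The fixed vectors of $\pi_0(\tau)$ are the multiples of a unit vector $\eta$. This vector is positive almost everywhere, and $\pi_0(\sigma)\eta=\eta$.
\item[(d)] For every tame sequence and every $g\in G$, we have $\langle\pi^k(g)v_k,v_k\rangle\to\langle\pi_0(g)\eta,\eta\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The number $1$ belongs to the spectrum of $\lambda(\tau)$. By Lemma \ref{lem-IMS}, for large $R$ there is a unit vector $F$, supported in $B_R$, with $\cE(F)\ll R^{-2}$. Fix a smooth function $f\ge0$ supported in $B_1$ with $\|f\|_2=1$, and put $F^\sharp=(|F|^2*f^2)^{1/2}$. This is a unit vector, and $\cE(F^\sharp)\le\cE(F)$ by the Cauchy--Schwarz inequality. Writing $F^\sharp(x)$ as the $L^2$ norm of $y\mapsto F(y)f(y^{-1}x)$, we see that its $H^1$ norm for $\sR$ is bounded. Its $H^1$ norm for $\lambda$ is then $O(e^R)$. As $R\to\infty$ we obtain a tame sequence, with $t_k=2R$.

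(b) Let $T$ be large. Take square roots in \eqref{weakgap}, and sum over those $s=t_k,\alpha t_k,\alpha^2t_k,\dots$ that exceed $T$. This gives $s_k\in[\alpha T,T]$ with $\|v_k-\pi^k(\phi_{s_k})v_k\|\ll T^{-1/20}+o(1)$. By \eqref{H1}, the upper limit in (b) is $O(T^{-1/20}+e^T\delta)$.

(c) The operators $\pi_0(\phi_s)$ are compact. So a bounded sequence in $L^2(\Omega)$ that satisfies the conclusion of (b) is precompact. This applies to $|v_k|$ for any tame sequence $(v_k)$. Since $\cE(|v_k|)\to0$, every limit point is a non-negative unit vector fixed by $\pi_0(\tau)$.

If $v\ge0$ is fixed, then $\{v>0\}$ is invariant, up to null sets, under the support of $\tau$. By density it is invariant under $G$. So $v=0$, or $v>0$ almost everywhere. If $v$ is real and fixed, then $|v|$ is fixed, hence so are the positive and negative parts of $v$. Thus $v$ has constant sign, and the space of fixed vectors is a line. Finally, $\pi_0(\sigma)\eta$ is a positive fixed unit vector, so it equals $\eta$.

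(d) By the proof of (c), $|v_k|\to\eta$. We may therefore replace $v_k$ by $\eta w_k$, where $|w_k|=1$ everywhere. Put
\[
D_k(g)=\langle\pi_0(g)\eta,\eta\rangle-\mathrm{Re}\langle\pi^k(g)\eta w_k,\eta w_k\rangle=\frac12\int_\Omega|g\cdot w_k-w_k|^2\,\eta\,\pi_0(g)\eta\,dx .
\]
We have $D_k(g)\to0$ if and only if $|g\cdot w_k-w_k|\to0$ in measure. So the elements $g$ with this property form a subgroup. By (b), the functions $D_k$ are asymptotically equicontinuous, so this subgroup is closed. It contains the support of $\tau$, because $\int D_k\,d\tau\to0$. It is therefore $G$, and (d) follows.
\end{proof}

Averaging (d) over $K\times K$ has two consequences. First, there is no tame sequence in a representation without $K$-fixed vectors, because $\langle\eta,1\rangle>0$. Second,
\begin{equation}\label{rtozero}
\text{if $v_k$ is tame in $\pi_{r_k}$, then } |\langle v_k,1\rangle|\to\langle\eta,1\rangle\text{ and }r_k\to0 .
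\end{equation}
Indeed, the average gives $|\langle v_k,1\rangle|^2\varphi_{r_k}\to\langle\eta,1\rangle^2\varphi_0$, where $\varphi_r$ is the spherical function. Evaluating at the identity gives the first limit, so $\varphi_{r_k}\to\varphi_0$ pointwise. For a non-zero, non-negative, bi-$K$-invariant $f\in C_c(G)$, the map $r\mapsto\int f\varphi_r$ is the Fourier transform of a non-negative integrable function on $\ka$. This forces $r_k\to0$.

\subsection{Decay away from the ground state}

Let $\cK$ be a closed $\pi(\tau)$-invariant subspace of an induced representation, and let $c>0$ and $\varrho\in[0,1]$. Consider the following property.
\begin{quote}
$\mathrm P(c,\varrho)$: for all $t\ge1/c$, every unit vector $v\in\cK$ with $\|v-\pi(\phi_t)v\|\le c$ satisfies $\cE(v)\ge c\min(\varrho^2,t^{-19/10})$.
\end{quote}

\begin{lemma}\label{lem-decay}
If $\mathrm P(c,\varrho)$ holds, then for all $v\in\cK$ and $n\ge1$,
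\[
\|\pi(\tau)^nv\|\ll_c\big(e^{-cn\varrho^2/2}+e^{-n^{1/100}}\big)\|v\|+e^{-\sqrt n}\|v\|_{H^1}.
\]
\end{lemma}

\begin{proof}
Let $P=\pi(\tau)$ and $t=n^{0.51}$, with $n$ large. Let $T_i$ be the Chebyshev polynomials and $(W_j)$ the simple random walk on $\mathbb Z$. Carne's formula reads $P^j=\mathbb E[T_{|W_j|}(P)]$. We have $\|T_i(P)\|\le1$. Since $\mu$ has compact support, $T_i(P)$ has norm at most $e^{Ci}$ on $H^1$. Split the expectation at $|W_j|=t/(2C)$ and use \eqref{H1}. For all $j\le n$ we get
\[
\|P^jv-\pi(\phi_t)P^jv\|\le\epsilon,\qquad\text{where}\qquad\epsilon\ll e^{-t/2}\|v\|_{H^1}+e^{-t^2/(8C^2n)}\|v\| .
\]
If $\|P^jv\|\le\epsilon/c$ for some $j\le n$, then $\|P^nv\|\le\epsilon/c$. Otherwise $\mathrm P(c,\varrho)$ applies to each $P^jv$, and
\[
\|P^{j+1}v\|^2\le\|P^jv\|^2-\cE(P^jv)\le\big(1-c\min(\varrho^2,t^{-19/10})\big)\|P^jv\|^2 .
\]
As $t^2/n=n^{0.02}$ and $nt^{-19/10}=n^{0.031}$, the lemma follows in both cases.
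\end{proof}

If $\mathrm P(c,1)$ fails for every $c$, then $\cK$ contains a tame sequence. So $\mathrm P(c,1)$ holds, for some $c$, in the following two spaces.
\begin{itemize}
\item The largest subrepresentation $L^2_{\rm ns}$ of $\lambda$ without $K$-fixed vectors.
\item The orthogonal complement $\eta^\perp$ in $\pi_0$. Indeed, a tame sequence in $\eta^\perp$ would be precompact, and its limit points would be fixed unit vectors.
\end{itemize}

\subsection{The variance}

Let $\mathbf m$ be the probability measure $\eta(x)\,\pi_0(g)\eta(x)\,d\tau(g)\,dx$ on $G\times\Omega$. Its projection to $\Omega$ is $\eta^2dx$. It is invariant under the involution $(g,x)\mapsto(g^{-1},g^{-1}x)$, which changes the sign of $\sa$. Write $\cE_r$ for the form $\cE$ in $\pi_r$. For $w\in L^2(\eta^2dx)$,
\begin{equation}\label{doob}
\cE_r(\eta w)=\frac12\int\big|e^{-ir(\sa(g,x))}w(g^{-1}x)-w(x)\big|^2d\mathbf m .
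\end{equation}
Put $\nabla w(g,x)=w(g^{-1}x)-w(x)$. We define a quadratic form on $\ka^*$ by
\[
Q(u)=\frac12\inf_w\int|u(\sa)-\nabla w|^2d\mathbf m .
\]

\begin{lemma}\label{lem-variance}
\begin{enumerate}
\item[(a)] The infimum is attained at a real function $w_u$, and $Q$ is positive definite.
\item[(b)] Let $s_k\to0$, $u_k\to u$ and $v_k\to v$ weakly in $L^2(\Omega)$. If $s_k^{-2}\cE_{s_ku_k}(v_k)$ is bounded, then $v\in\C\eta$ and $\liminf s_k^{-2}\cE_{s_ku_k}(v_k)\ge Q(u)\|v\|^2$.
\item[(c)] As $n\to\infty$, the operator $\pi_{u/\sqrt n}(\sigma)^n$ converges strongly to $e^{-Q(u)/2}\,\Pi$, where $\Pi$ is the orthogonal projection onto $\C\eta$.
\item[(d)] There is $c>0$ such that, for every $r$, $\mathrm P(c,\min(\|r\|,1))$ holds in $\pi_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $P=\pi_0(\tau)$ and $Dv(x)=\int u(\sa(g,x))\pi_0(g)v(x)\,d\tau(g)$. The operator $D$ is bounded on $L^2$ and on $H^1$. A function $w$ is a minimiser if and only if $(1-P)(\eta w)=-D\eta$. By antisymmetry, $\langle D\eta,\eta\rangle=\int u(\sa)d\mathbf m=0$. So it is enough to show that $\sum_n\|P^nD\eta\|<\infty$.

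Apply Lemma \ref{lem-decay} in $\eta^\perp$ to the vector $(1-P)1$ and sum over $n\ge m$. This gives $\|P^m1-\langle1,\eta\rangle\eta\|\ll e^{-m^{1/200}}$. Hence $D\eta$ is within $O(e^{-m^{1/200}})$ of a vector $v_m$ that has bounded $L^2$ norm and $H^1$ norm at most $e^{O(m)}$. Now apply Lemma \ref{lem-decay} to $(1-P)v_m\in\eta^\perp$, with $m=\lceil n^{1/3}\rceil$. We obtain $\|P^n(1-P)D\eta\|\ll n^{-3}$. Since $P^nD\eta\to0$, it follows that $\|P^nD\eta\|\ll n^{-2}$, as required.

If $Q(u)=0$, then $u(\sa)=\nabla w_u$, and $v=\eta e^{iw_u}$ satisfies $\cE_u(v)=0$ by \eqref{doob}. The constant sequence $v$ is then tame, and \eqref{rtozero} gives $u=0$.

(b) Write $v_k=\eta w_k$. The function whose square is integrated in \eqref{doob}, divided by $s_k$, equals
\[
s_k^{-1}\nabla w_k-iu(\sa)\,w_k(g^{-1}x)+o(1)\qquad\text{in }L^2(\mathbf m).
\]
This sequence is bounded, so $\nabla w_k\to0$. Hence $\cE_0(v)=0$, that is, $v=z\eta$ for some $z\in\C$. The second term then tends weakly to $-izu(\sa)$. Every weak limit point of the first term lies in the closure of the range of $\nabla$. The claim follows from the weak lower semicontinuity of the norm.

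(c) Let $s=n^{-1/2}$. The vectors $v_s=\eta e^{isw_u}$ tend to $\eta$, and $s^{-2}\cE_{su}(v_s)\to Q(u)$ by dominated convergence. Together with (b), this says that the forms $n\cE_{su}$ converge in the sense of Mosco to the form equal to $Q(u)\|v\|^2$ on $\C\eta$ and to $+\infty$ elsewhere. Mosco convergence implies strong convergence of the resolvents \cite{Mos}. By the Stone--Weierstrass theorem, $f\big(n(1-\pi_{su}(\tau))\big)\to f(Q(u))\Pi$ strongly for every $f\in C_0([0,\infty))$. Hence $\pi_{su}(\tau)^{\lfloor n/2\rfloor}\to e^{-Q(u)/2}\Pi$. For odd $n$, use in addition that $\pi_{su}(\sigma)\to\pi_0(\sigma)$ and $\pi_0(\sigma)\eta=\eta$.

(d) Otherwise there is a tame sequence $v_k$ in $\pi_{r_k}$, with $r_k\ne0$ and $\cE_{r_k}(v_k)=o(\|r_k\|^2)$. By \eqref{rtozero}, $r_k\to0$ and every weak limit point of $(v_k)$ is non-zero. This contradicts (a) and (b), applied along a subsequence with $s_k=\|r_k\|$.
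\end{proof}

\subsection{End of proof}

\begin{proof}[Proof of Theorem \ref{thm-llt}]
Let $f_1,f_2\in C_c^\infty(G)$ and $f(g)=\langle\lambda(g)f_1,f_2\rangle$. Let $f_i'$ be the projection of $f_i$ onto $L^2_{\rm ns}$. By the Plancherel theorem, for a suitable Lebesgue measure $dr$,
\[
\sigma^n(f)=\langle\lambda(\sigma)^nf_1',f_2'\rangle+\int_{\ka^*}\big\langle\pi_r(\sigma)^n\pi_r(f_1),\pi_r(f_2)\big\rangle_{\HS}\,|\mathbf c(r)|^{-2}dr,
\]
where $\mathbf c$ is Harish-Chandra's function. Near the origin,
\[
|\mathbf c(r)|^{-2}=(c_G+o(1))\prod_\gamma\langle\gamma,r\rangle^2,
\]
where $c_G>0$ and $\gamma$ runs over the positive indivisible restricted roots \cite[Chapter IV]{Hel}.

We apply Lemma \ref{lem-decay} to $f_1'$. Using Lemma \ref{lem-variance}(d), we also apply it to the images under $\pi_r(f_1)$ of the vectors of an orthonormal basis. The first term, and the integral over $\|r\|\ge1$, are then $O\big(e^{-n^{1/200}}\|f_1\|_{H^1}\|f_2\|_2\big)$. For $\|r\|\le1$, the Hilbert--Schmidt inner product is $O(e^{-c'n\|r\|^2}+e^{-n^{1/200}})$, for some $c'>0$. Moreover $r\mapsto\pi_r(f_i)$ is continuous for the Hilbert--Schmidt norm.

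Substitute $r=u/\sqrt n$. By Lemma \ref{lem-variance}(c) and dominated convergence,
\[
n^{\ell/2}\sigma^n(f)\longrightarrow c_\mu\,\langle\Pi\,\pi_0(f_1),\pi_0(f_2)\rangle_{\HS}=c_\mu\int_Gf(g)\langle\pi_0(g)\eta,\eta\rangle\,dg,
\]
where $c_\mu=c_G\int e^{-Q(u)/2}\prod_\gamma\langle\gamma,u\rangle^2du\in(0,\infty)$. Every function in $C_c(G)$ is a uniform limit of linear combinations of such functions $f$, with supports in a fixed compact set. Since the measures $\sigma^n$ are positive, \eqref{LLT} follows.
\end{proof}

\section{Consequences for open sets of measures}\label{sec-appl}

\subsection{Densities and small steps}

\begin{lemma}\label{lem-open}
Let $\mu_0$ be a symmetric probability measure whose support generates a dense subgroup. Suppose that there are $\eps\in(0,c_0]$ and $J\ge1$ such that, for arbitrarily large $t$, the confined measures of $\mu_0$ satisfy $Z(\tau_{n,\eps t},t)<e^{c_0t}$ for some $n\in[t,Jt]$. Then for every $V_0$ there is a weak neighbourhood of $\mu_0$ in which every symmetric compactly supported $\mu$ with $\int|g|^2d\mu\le V_0$ is admissible and satisfies \eqref{F}. In particular $\mu_0$ is stable.
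\end{lemma}

\begin{proof}
The function $\mu\mapsto\rho(\mu)$ is lower semicontinuous. So $V(\mu)$ is bounded near $\mu_0$, in terms of $V_0$. We fix $t$, $n$ and $R=\eps t$ as in the hypothesis, with $t$ so large that $n\le c_0tR^2/V(\mu)$ near $\mu_0$.

The quantity $Z(\tau_{n,R},t)$ equals $\rho(\mu)^{-4n}$ times the integral against $\mu^{\otimes4n}$ of a bounded, non-negative, upper semicontinuous function. It is therefore upper semicontinuous in $\mu$, and \eqref{F} holds near $\mu_0$.

There is a neighbourhood of the identity in which any elements whose logarithms generate $\kg$ generate a dense subgroup \cite[Theorem 2.1]{BGe}. Such elements can be found among words in finitely many points of the support of $\mu_0$. Hence the support of $\mu$ generates a dense subgroup for all $\mu$ near $\mu_0$. Stability follows from Theorem \ref{thm-llt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-density}]
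The support of $\mu_0$ has positive Haar measure, so it generates $G$. Write $\sigma=\omega_1+\omega_2$, where $\omega_1\ge0$ has a density in $L^2$ and $\omega_2\ge0$ has mass at most $1/2$. Then
\[
\sigma^{2n}=\omega_2^{2n}+\sum_{j<2n}\sigma^{2n-j-1}*\omega_1*\omega_2^j,
\]
so that $\|\sigma^{2n}*\phi_t\|_2\le4^{-n}\|\phi_t\|_2+2\|\omega_1\|_2$. For $n=\lceil dt\rceil$ this is bounded as $t\to\infty$, and Lemma \ref{lem-open} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-identity}]
Let $\mu$ be the measure in the statement and let $m=\lceil\eps^{-2}\rceil$. Let $\eps\to0$ and $Y_i\to X_i$. By the central limit theorem on Lie groups \cite{SV}, $\mu^m$ converges weakly to the law $\mu_0$ at time $1$ of the diffusion with generator $\frac1{2k}\sum_iX_i^2$. This law is symmetric, and it is absolutely continuous by H\"ormander's theorem.

Let $f(g)=\|\Ad g\|_{\HS}^2$. By symmetry, $\int f(sg)\,d\mu(s)\le(1+O(\eps^2))f(g)$. So $\int f\,d\mu^m$ stays bounded, and hence so does $\int|g|^2d\mu^m$. By Lemma \ref{lem-open} and the previous proof, $\mu^m$ is eventually admissible and satisfies \eqref{F}. Theorem \ref{thm-llt} then applies to $\mu$.
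\end{proof}

\subsection{Algebraic measures}

We now assume that $G$ has trivial centre, and we view it as a subgroup of $\mathrm{GL}(\kg)$. Let $H^{(r)}$ be the $r$-neighbourhood of $H$ for the Hilbert--Schmidt norm. Let $P_\delta$ be the normalised indicator function of $\{g:\|g-1\|_{\HS}<\delta\}$. The letter $H$ always denotes a proper closed connected subgroup. We use the flattening lemma of \cite{BdS}, in the form proved for non-compact groups in \cite[Section 4]{BIS}.

\begin{lemma}[\cite{BIS}]\label{lem-BIS}
Given $a,\kappa>0$, there are $b,\gamma>0$ such that the following holds for $\delta$ small enough. Let $\omega$ be a symmetric probability measure supported in $\{\|g-1\|_{\HS}<\delta^{-b}\}$. Suppose that $\|\omega*P_\delta\|_2\ge\delta^{-a}$, and that $(\omega*\omega)(H^{(r)})\le\delta^{-\gamma}r^\kappa$ for all $r\ge\delta$ and all $H$. Then $\|\omega*\omega*P_\delta\|_2\le\delta^\gamma\|\omega*P_\delta\|_2$.
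\end{lemma}

Let $\mu_0$ be as in Theorem \ref{thm-algebraic}, and define $\tau$ using $\mu_0$. We will use repeatedly the inequality $\tau^m(E)^2\le\tau^{2m}(E^{-1}E)$, which holds because $\tau$ is symmetric.

\begin{lemma}\label{lem-dioph}
There are $C_2\ge1$ and $c_2>0$ such that $\tau^{2m}\big(B_1\cap H^{(e^{-C_2m})}\big)\ll e^{-c_2m}$ for all $m\ge0$ and all $H$.
\end{lemma}

\begin{proof}
We may assume $m\ge1$. Let $r=e^{-C_2m}$, and let $E$ be the intersection of $H^{(r)}$ with the support of $\tau^{2m}$. Let $\mathcal A\subset\mathrm{End}(\kg)$ be the algebra spanned by $G$. There are unit vectors $X,Y\in\kg$ such that the linear form $l(b)=\langle bX,Y\rangle$ vanishes on $H$. To see this, take $X$ in the Lie algebra of $H$ and $Y$ orthogonal to it, or any orthonormal pair if $H$ is trivial. By irreducibility and compactness, the norm of $l$ on $\mathcal A$ is bounded below.

Suppose that $E$ generates $\mathcal A$ as a unital algebra. Then $\mathcal A$ has a basis $(b_i)$ made of products of at most $\dim\mathcal A$ elements of $E$. These satisfy $\|b_i\|\le e^{O(m)}$ and $|l(b_i)|\le e^{O(m)}r$. In the algebraic basis of $\kg$, some maximal minor of the matrix formed by the entries of the $b_i$ is non-zero. By Liouville's inequality, its modulus is at least $e^{-O(m)}$. Cramer's rule then gives $\|l\|\le e^{O(m)}r$. This is a contradiction if $C_2$ is large.

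So $E$ lies in $G\cap\mathcal A'$ for some proper unital subalgebra $\mathcal A'$ of $\mathcal A$. This set is a proper closed subgroup of $G$. It belongs to a fixed semialgebraic family, so it has $O(1)$ connected components. Let $H'$ be its identity component. Then $E\cap B_1$ is a union of $O(1)$ sets $E'$ with $E'^{-1}E'\subset B_1\cap H'$. Each of them satisfies $\tau^{2m}(E')^2\le\tau^{4m}(B_1\cap H')$. This decays exponentially, uniformly in $H'$, because $\rho_{\rm sub}<\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-algebraic}]
Let $t$ be large. Put $\delta=e^{-t}$, $n=\lceil t\rceil$, $R=\eps t$ and $\nu=\tau_{n,R}$, where $\eps$ will be chosen below. Let $\kappa=c_2/(2C_2)$. We claim that, for every $J$,
\begin{equation}\label{nonconc}
\nu(xH^{(r)})\le e^{O_J(R)}r^\kappa\qquad\text{for all }x\in B_{JR},\ r\in[\delta,1]\text{ and all }H .
\end{equation}
For $m\le n$ we have $\nu\le\tau_{n-m,R}*\tau_{m,R}$. So the left-hand side is at most $e^{O(R)}$ times the supremum of $\tau^m(B_R\cap yH^{(r)})$ over $y\in B_{(J+1)R}$. The set $B_R\cap yH^{(r)}$ is a union of $e^{O(R)}$ sets $E$ with $E^{-1}E\subset B_1\cap H^{(r')}$, where $r'=e^{O_J(R)}r\ge r$. If $r'\ge1$, then \eqref{nonconc} is trivial. Otherwise take $m=\lfloor\log(1/r')/C_2\rfloor\le n$ and apply Lemma \ref{lem-dioph}. This proves the claim.

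Let $b,\gamma$ be given by Lemma \ref{lem-BIS} for this $\kappa$ and for $a=c_0/4$. Let $J=2^k$ with $k>d/\gamma$. If $\nu(G)\le\delta^{\gamma/2}$, then $Z(\nu^J,t)\ll\delta^{J\gamma-d}\le1$.

Otherwise, put $\omega=\nu/\nu(G)$. Let $\eps$ be small enough in terms of $J$, $b$ and $\gamma$. By \eqref{nonconc}, every power $\omega^j$ with $j\le J$ satisfies $\omega^j(H^{(r)})\le\delta^{-\gamma}r^\kappa$ for $r\ge\delta$, and it also satisfies the support condition of Lemma \ref{lem-BIS}. Initially $\|\omega*P_\delta\|_2\ll\delta^{-d/2}$. Each squaring gains a factor $\delta^\gamma$ until the norm falls below $\delta^{-a}$, and no squaring increases it. So $\|\omega^J*P_\delta\|_2\le\delta^{-a}$. By Lemma \ref{lem-Z}, $Z(\nu^J,t)\le e^{O(JR)}e^{c_0t/2}$.

In both cases, $Z(\tau_{Jn,R},t)\le Z(\nu^J,t)<e^{c_0t}$ if $\eps$ is small. Lemma \ref{lem-open} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-psl}]
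Put $\rho_k=\sqrt{2k-1}/k$. This is the spectral radius of the simple random walk on the free group of rank $k$. The return probabilities of that walk at time $2n$ are $\asymp\rho_k^{2n}n^{-3/2}$ \cite{Woe}, and they bound $\mu_{\mathbf g}^{2n}(\{e\})$ from below. If $\mathbf g\notin\mathcal W$, any limit of the measures $n^{3/2}\rho^{-n}\mu_{\mathbf g}^n$ therefore has an atom at the identity. So the LLT fails.

The set $\mathcal W$ is open because $\rho$ is lower semicontinuous. By weak approximation, $\mathrm{SL}_2(\mathbb Q(\sqrt2))$ is dense in $\mathrm{SL}_2(\R)^2$ through its two real embeddings. Bases of Schottky groups form a non-empty open subset of $G^k$. Hence the tuples with algebraic entries that freely generate a free group $\Gamma$ are dense in $G^k$.

Let $\mathbf g\in\mathcal W$ be such a tuple. The group $\Gamma$ is not discrete, since otherwise $\rho(\mu_{\mathbf g})=\rho_k$. Proper connected subgroups of $G$ are solvable, so a closed subgroup of positive dimension is either $G$ or solvable. Hence $\Gamma$ is dense. For every $H$, the group $\Gamma\cap H$ is amenable. So $\mu_{\mathbf g}$ acts on $\ell^2(\Gamma/\Gamma\cap H)$ with norm at most $\rho_k$, and $\mu_{\mathbf g}^n(H)\le\rho_k^n$. Thus $\rho_{\rm sub}\le\rho_k<\rho$. By Theorem \ref{thm-algebraic}, the LLT holds on a neighbourhood of $\mathbf g$.
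\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} T. B\'enard and E. Breuillard, \emph{Local limit theorems for random walks on nilpotent Lie groups}, arXiv:2304.14551.

\bibitem{BdS} Y. Benoist and N. de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. 205 (2016), 337--361.

\bibitem{Bou} P. Bougerol, \emph{Th\'eor\`eme central limite local sur certains groupes de Lie}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 403--432.

\bibitem{BG} J. Bourgain and A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$}, Invent. Math. 171 (2008), 83--121.

\bibitem{BY} J. Bourgain and A. Yehudayoff, \emph{Expansion in $\mathrm{SL}_2(\R)$ and monotone expanders}, Geom. Funct. Anal. 23 (2013), 1--41.

\bibitem{BIS} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. 208 (2017), 715--802.

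\bibitem{BGe} E. Breuillard and T. Gelander, \emph{On dense free subgroups of Lie groups}, J. Algebra 261 (2003), 448--467.

\bibitem{Car} T. K. Carne, \emph{A transmutation formula for Markov chains}, Bull. Sci. Math. 109 (1985), 399--405.

\bibitem{CFKS} H. Cycon, R. Froese, W. Kirsch and B. Simon, \emph{Schr\"odinger operators}, Springer, 1987.

\bibitem{Hel} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem{Her} C. Herz, \emph{Sur le ph\'enom\`ene de Kunze--Stein}, C. R. Acad. Sci. Paris S\'er. A 271 (1970), 491--493.

\bibitem{KI} Y. Kawada and K. It\^o, \emph{On the probability distribution on a compact group. I}, Proc. Phys.-Math. Soc. Japan 22 (1940), 977--998.

\bibitem{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986), 1--19.

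\bibitem{Kog} C. Kogler, \emph{Local limit theorem for random walks on symmetric spaces}, arXiv:2211.11128.

\bibitem{Kos} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963), 327--404.

\bibitem{Mos} U. Mosco, \emph{Composite media and asymptotic Dirichlet forms}, J. Funct. Anal. 123 (1994), 368--421.

\bibitem{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021), 1--209.

\bibitem{PS} O. Pikhurko and K. Sakamoto, \emph{A zero-one law for the spectral gap property of pairs in $\mathrm{SU}(2)$}, arXiv:2603.17869.

\bibitem{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991), 207--227.

\bibitem{Sto} C. Stone, \emph{A local limit theorem for nonlattice multi-dimensional distribution functions}, Ann. Math. Statist. 36 (1965), 546--551.

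\bibitem{SV} D. W. Stroock and S. R. S. Varadhan, \emph{Limit theorems for random walks on Lie groups}, Sankhy\=a Ser. A 35 (1973), 277--294.

\bibitem{Tes} R. Tessera, \emph{Asymptotic isoperimetry on groups and uniform embeddings into Banach spaces}, Comment. Math. Helv. 86 (2011), 499--535.

\bibitem{V13} P. P. Varj\'u, \emph{Random walks in compact groups}, Doc. Math. 18 (2013), 1137--1175.

\bibitem{V15} P. P. Varj\'u, \emph{Random walks in Euclidean space}, Ann. of Math. 181 (2015), 243--301.

\bibitem{Wan} W. Wang, \emph{Dimension of a minimal nilpotent orbit}, Proc. Amer. Math. Soc. 127 (1999), 935--936.

\bibitem{Woe} W. Woess, \emph{Random walks on infinite graphs and groups}, Cambridge University Press, 2000.

\bibitem{Won} R. Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993), 177--184.

\end{thebibliography}

\end{document}
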